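\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Uc}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{The basins of attraction of the Green currents}
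\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every endomorphism of $\P^k(\C)$ and every bidegree $(p,p)$, we determine
all the positive closed currents whose normalized pull-backs converge to the
Green current $T^p$. The criterion involves only finitely many totally
invariant subvarieties. For currents of integration, it gives a sharp form of a
conjecture of Dinh and Sibony.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be an endomorphism of $X:=\P^k$ of algebraic degree $d\geq2$ and let
$\omega$ be the Fubini--Study form of mass $1$. For $1\le p\le k$, we denote by
$\Cc_p$ the compact set of (strongly) positive closed $(p,p)$-currents of mass
$1$, and we always write $q:=k-p$. The operator $L:=d^{-p}f^*$ acts
continuously on $\Cc_p$ \cite{DS07}. The forms $L^n\omega$ converge to the
\emph{Green current} $T$, which has continuous potentials, and
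$L^n\omega^p\to T^p$. The \emph{equidistribution problem} asks for which
$S\in\Cc_p$ one has $L^nS\to T^p$.

An analytic set is \emph{totally invariant} if it is equal to its preimage.
There are finitely many such sets \cite{DS08}. The union of those different
from $X$ is the \emph{exceptional set} $\Ec$, and we call their irreducible
components the \emph{exceptional varieties}. For $p=k$ the problem is solved by
the next theorem. It is due to Brolin, Lyubich and Freire--Lopes--Ma\~n\'e
\cite{Bro65,Lyu83,FLM83} when $k=1$, and to Dinh--Sibony \cite{DS03,DS10} in
general, after work by Forn\ae ss--Sibony and Briend--Duval \cite{FS95,BrD01}.

\begin{theorem}\label{t:points}
We have $L^n\delta_a\to T^k$ if and only if $a\notin\Ec$. The convergence is
locally uniform in $a\in X\setminus\Ec$.
\end{theorem}

Convergences of this type underlie the construction of equilibrium states in
\cite{BD23} and the equidistribution of weighted periodic graphs in
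\cite{BB23}. Both papers assume that the local degrees of $f^n$ grow
subexponentially, which forces $\Ec=\emptyset$. For arbitrary $f$ and $p$, Dinh
and Sibony proposed the following sufficient condition
\cite[Conjecture 1.4]{DS08}. By convention, $\dim\emptyset=-\infty$.

\begin{conjecture}\label{c:ds}
Let $Z\subset X$ be an analytic set of pure codimension $p$ such that
$\dim(Z\cap E)\le\dim E-p$ for every exceptional variety $E$. Then
$L^n[Z]\to\deg(Z)\,T^p$.
\end{conjecture}

For $p=1$ the conjecture is proved in \cite{DS08}, see also
\cite{FS95,Gue03,Taf11}. Favre and Jonsson \cite{FJ03,FJ07} found a necessary
and sufficient condition for $(1,1)$-currents on $\P^2$. The problem of finding
one in higher dimension is raised in \cite{DS08}. For $1<p<k$, convergence has
been established for linear subspaces outside a pluripolar family \cite{RS97},
for all $S$ when $f$ is generic \cite{DS09}, for currents which are smooth on
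a suitable invariant analytic set \cite{Ahn16}, and for non-pluripolar currents
\cite{AV23}.

Here we solve the equidistribution problem for all $f$, all $p$ and all $S$.
The answer uses two notions. If an analytic set $E$ is defined by homogeneous
polynomials $P_i$ of degree $D$, we set
$\omega_E:=\frac1{2D}dd^c\log\sum|P_i|^2$. This form is smooth outside $E$.

\begin{definition}\label{d:proper}
Let $E$ be irreducible of codimension $c\geq1$. A current $S\in\Cc_p$
\emph{meets $E$ properly} if
\[
\int_{X\setminus E}S\wedge\omega_E^j\wedge\omega^{q-j}=1
\quad\text{for all }0\le j\le\min(c-1,q).
\]
\end{definition}

This does not depend on the $P_i$. For $S=[Z]/\deg Z$, it means that
$\dim(Z\cap E)\le\dim E-p$, see Lemma \ref{l:proper}.

\begin{definition}\label{d:fa}
For an irreducible analytic set $Y\neq X$, let $o_n(Y)$ be the smallest order
of vanishing along $Y$ of $P\circ f^n$, where $P$ ranges over the homogeneous
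polynomials vanishing on $f^n(Y)$. An exceptional variety $E$ is \emph{fully
attracting} if $\inf_n d^{-n}o_n(E)>0$.
\end{definition}

Exceptional hypersurfaces are fully attracting, and so is the origin for a
homogeneous polynomial map of $\C^k$. For $(x,y)\mapsto(2x+y^2,x^2)$, the
origin is exceptional but not fully attracting. For points of $\P^2$, the
numbers $o_n$ are the attraction rates of \cite{FJ03}.

\begin{theorem}\label{t:main}
Let $f$ be an endomorphism of $\P^k$ of algebraic degree $d\ge2$, let
$1\le p\le k$ and $S\in\Cc_p$. The following are equivalent:
\begin{enumerate}
\item $L^nS\to T^p$;
\item some subsequence of $(L^nS)$ converges to $T^p$;
\item $S$ has no mass on $\Ec$ and meets properly every fully attracting
exceptional variety.
\end{enumerate}
The convergence is uniform on every compact set of currents satisfying {\rm(3)}.
\end{theorem}

We do not obtain a rate of convergence. Luo and Meng \cite{LM26} recently
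showed that exceptional varieties are linear. We do not use this, but it allows
one to take for $\omega_E$ the pull-back of a Fubini--Study form by the
projection from $E$.

Theorem \ref{t:main} contains Conjecture \ref{c:ds}, and shows which part of
its hypothesis is needed.

\begin{corollary}\label{c:var}
Let $Z$ be an analytic set of pure codimension $p$. Then
$L^n[Z]\to\deg(Z)\,T^p$ if and only if no component of $Z$ lies in $\Ec$ and
$\dim(Z\cap E)\le\dim E-p$ for every fully attracting exceptional variety $E$.
\end{corollary}

A positive closed current of bidimension $(q,q)$ has no mass on analytic sets
of dimension less than $q$. Testing (3) on subvarieties contained in, or
containing, an exceptional variety, we also get the optimal version of the
theorem for generic maps in \cite{DS09}.

\begin{corollary}
We have $L^nS\to T^p$ for all $S\in\Cc_p$ if and only if $\dim\Ec<k-p$ and no
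exceptional variety is fully attracting. In this case the convergence is
uniform and $T^p$ is the only fixed point of $L$ in $\Cc_p$. This holds for
every $p$ when $\Ec=\emptyset$.
\end{corollary}

The proof is organized around the notion of a sequence of currents
\emph{avoiding} an analytic set. This is a version at exponentially small
scales of the vanishing of the density currents of \cite{DS18}. We handle it
with the Monge--Amp\`ere energy pairing and the comparison of capacities of
\cite{Kol98}. By induction on $q$, any limit $S$ of pull-backs satisfies
$S\wedge T=T^{p+1}$. We combine the super-potentials and the regularization
method of \cite{DS09} with a Jacobian estimate in the spirit of
\cite{FS95,Gue03}. This shows that $S=T^p$ as soon as suitable tensor products
avoid the diagonal of $X\times X$. We then examine the diagonal over each
subvariety $Y$. If $\dim Y\ge p$, we count preimages in the Zariski closure of
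the orbit of $Y$. If $\dim Y<p$, Teissier's inequalities for mixed
multiplicities show that only the fully attracting varieties can be an
obstruction.

\section{Currents avoiding an analytic set}

An \emph{$s$-current} is a positive closed current of bidimension $(s,s)$. All
our sequences of currents have bounded mass. Identities between currents are
checked for smooth data and extended by continuity. We use the chordal distance
on $X$, with $\dist(\cdot,\emptyset)=1$.

Fix a lift $\tilde f$ of $f$ to $\C^{k+1}$, scaled so that
$G:=\lim d^{-n}\log|\tilde f^n|\ge\log|z|$. Then $\omega=T+dd^cg$, where
$g:=\log|z|-G\le0$ is continuous. The operator $\Lambda:=d^{-s}f_*$ preserves
the mass of $s$-currents. Both $L$ and $\Lambda$ commute with the product by
$T$. For a homogeneous polynomial $P$ of degree $D$, we set
$u_P:=D^{-1}\log|P|-G$. Points of $X\times X$ are denoted by $(w,z)$. We let
$\Delta$ be the diagonal, $\Delta_Y:=\Delta\cap(Y\times Y)$ and
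$F_m:=f^m\times f^m$.

\subsection{The energy pairing}
Let $M$ be a projective manifold and $\tau$ a positive closed $(1,1)$-current
with continuous potentials in a K\"ahler class. By default, $\tau$ is $T$ on
$X$, $T_w+T_z$ on $X\times X$, and a K\"ahler form elsewhere. Let $\Pc$ be the
set of continuous functions $u\le0$ with $\tau_u:=\tau+dd^cu\ge0$. For an
$s$-current $\Theta$, $j\le s+1$ and $u_i\in\Pc$, set
\[
\la u_1,\dots,u_j\ra_\Theta:=\sum_{i=1}^j\int|u_i|\,
\tau_{u_1}\wedge\dots\wedge\tau_{u_{i-1}}\wedge\tau^{s+1-i}\wedge\Theta .
\]
We write $u[j]$ for $j$ entries equal to $u$. The pairing is additive and
weakly continuous in $\Theta$. If $j\le s$, it is unchanged when $\Theta$ is
replaced by $\tau\wedge\Theta$. Stokes' formula shows that it is symmetric,
hence affine and non-increasing in each $u_i$. We will use the following
standard consequences.

\begin{itemize}
\item[\bf(E1)] If $u_i\le tu_i'+C$ with $0<t\le1$, then
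$t^j\la u'_1,\dots,u'_j\ra_\Theta\le\la u_1,\dots,u_j\ra_\Theta+jC\|\Theta\|$.
\item[\bf(E2)] $\la u_1,\dots,u_j\ra_\Theta=\la u_1,\dots,u_i\ra_\Theta+
\la u_{i+1},\dots,u_j\ra_{\tau_{u_1}\wedge\dots\wedge\tau_{u_i}\wedge\Theta}$.
\item[\bf(E3)] Replacing a factor $\alpha$ of $\Theta=\alpha\wedge\Theta'$ by
$\alpha+dd^c\rho$, both positive with continuous potentials, changes the
pairing by $O(\|\rho\|_\infty\|\Theta'\|)$. Replacing $\tau$ by
$\tau+dd^c\rho$ and $u_i$ by $u_i-\rho$ changes it by
$O(\|\rho\|_\infty\|\Theta\|)$.
\item[\bf(E4)] If $S\in\Cc_p$, $j\le q+1$ and the $u_i$ depend only on $w$, then
$\la u_1,\dots,u_j\ra_{S\otimes R}\le C\|R\|\la u_1,\dots,u_j\ra_S$.
\end{itemize}

We write $v^K:=\max(v,-K)$. A \emph{potential} of an analytic set $Y\ne M$ is a
$\tau$-p.s.h.\ function $v\le0$, continuous outside $Y$, such that
$a\log\dist(\cdot,Y)-a\le v\le a^{-1}\log\dist(\cdot,Y)+a$ for some $a\geq1$.
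Potentials exist by \L ojasiewicz's inequality. For instance,
$\psi(w,z):=\log|w\wedge z|-G(w)-G(z)$ is a potential of $\Delta$. As $v^K=v$
on the open set $\{v>-K\}$, we have
\begin{equation}\label{e:concave}
\la v^K[j]\ra_\Theta=\sum_{i<j}\int_0^Km_i(t)\,dt,\qquad
m_i(t):=\|\Theta\|-\int_{\{v>-t\}}\tau_v^i\wedge\tau^{s-i}\wedge\Theta .
\end{equation}
In particular, $K^{-1}\la v^K[j]\ra_\Theta$ is non-increasing in $K$.

Suppose that $P_1,\dots,P_j$ form a regular sequence and that $u_{P_i}\le0$.
Letting $t_1,\dots,t_j$ tend to infinity one after the other, we see that
$\la u_{P_1}^{t_1},\dots,u_{P_j}^{t_j}\ra_{[X]}$ increases to a finite limit.
Indeed, the $i$-th term tends to a multiple of the integral of
$|u_{P_i}|T^{k+1-i}$ over $\{P_1=\dots=P_{i-1}=0\}$. By (E1), it follows that
\begin{equation}\label{e:bounded}
\la v^K[j]\ra_{[X]}=O(1)\quad
\text{if $v$ is a potential of $Y\subset X$ and $j\le\codim Y$.}
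\end{equation}

\begin{lemma}\label{l:proper}
Let $E\subset X$ be irreducible of codimension $c\ge1$, with potential $v$, and
let $S\in\Cc_p$. Then $S$ has no mass on $E$ if and only if
$\la v^K\ra_S=o(K)$. It meets $E$ properly if and only if
$\la v^K[\min(c,q+1)]\ra_S=o(K)$. For $S=[Z]/\deg Z$, the latter means that
$\dim(Z\cap E)\le q-c=\dim E-p$.
\end{lemma}

\begin{proof}
By (E1) and (E3), the two estimates depend neither on $v$ nor on $\tau$. So we
can apply \eqref{e:concave} with $\tau=\omega$ and $\tau_v=\omega_E$.

By Crofton's formula, $D^j\int_{Z\setminus E}\omega_E^j\wedge\omega^{q-j}$
counts the points of $Z\setminus E$ lying on $q-j$ generic hyperplanes and on
$j$ generic members of the linear system spanned by the $P_i$. If
$\dim(Z\cap E)<q-j$, the hyperplanes have no common point on $Z\cap E$, and the
count is the B\'ezout number $D^j\deg Z$. If $\dim(Z\cap E)=q-j$, they cut
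$Z\cap E$ in a non-empty finite set, and the count is smaller.
\end{proof}

\subsection{Tame forms and tubes}
Fix a sequence $K_n\to\infty$, called the \emph{scale}. We often omit the index
$n$. The \emph{tubes} around an analytic set $Y$ are the sets
$Y(\eps):=\{\dist(\cdot,Y)<e^{-\eps K_n}\}$. A \emph{tame form} is a sequence
$\alpha_n$ of positive closed $(1,1)$-currents with continuous potentials such
that $\alpha_n\le C\tau_{u_n}$, where $u_n\in\Pc$, $u_n\ge-CK_n$ and $C$ is
independent of $n$. This notion does not depend on $\tau$. It is stable under
sums and under pull-back by a fixed holomorphic map.

\begin{definition}
A sequence of $s$-currents $\Theta_n$ \emph{avoids} $Y$ if, for every tame form
$\alpha_n$ and every $\eps>0$, the mass of $\alpha_n^s\wedge\Theta_n$ on
$Y(\eps)$ tends to $0$.
\end{definition}

Multiplying the scale by a constant does not affect this property.

\begin{lemma}\label{l:criterion}
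Let $v$ be a potential of $Y$. Then $\Theta$ avoids $Y$ if and only if
$\la v^K[s+1]\ra_\Theta=o(K)$.
\end{lemma}

\begin{proof}
We have $|v^K|\le K$ everywhere and $|v^K|\le a\eps K+a$ outside $Y(\eps)$.
This gives the direct implication.

For the converse, take $u\in\Pc$ with $u\ge-CK$, $0<\eps<1/2$, and $0<t\le1$
with $tC\le\eps$. The open set $O:=\{v^K<tu-\eps K\}$ contains
$\{v<-2\eps K\}$. Comparing the total masses for $v^K$ and
$\max(v^K,tu-\eps K)$, we get
\[
t^s\int_O\tau_u^s\wedge\Theta\le\int_O\tau_{tu}^s\wedge\Theta
\le\int_{\{v^K\le tu-\eps K\}}\tau_{v^K}^s\wedge\Theta
\le\frac{\la v^K[s+1]\ra_\Theta}{\eps K}\to0 .\qedhere
\]
\end{proof}

By \eqref{e:concave}, a constant sequence avoids $Y$ at one scale if and only
if it does so at all scales. We then say that the current itself avoids $Y$.

\begin{lemma}\label{l:functorial}
\begin{enumerate}
\item If $\Theta$ avoids $Y$ and $Y'$, it avoids every analytic subset of
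$Y\cup Y'$. So do all smaller currents, and $\alpha\wedge\Theta$ for $\alpha$
tame. If the $\Theta_n$ are supported on a fixed analytic set $V$ and avoid
$Y\cap V$, they avoid $Y$.
\item Let $\pi\colon M'\to M$ be holomorphic and $\omega_{M'}$ a K\"ahler form.
A sequence $\Theta$ on $M'$ avoids $\pi^{-1}(Y)$ if and only if
$\pi_*(\omega_{M'}^i\wedge\Theta)$ avoids $Y$ for all $i\geq0$. In particular,
if $\Theta$ avoids $Y$, then any tensor product $\Theta\otimes\Theta'$, and the
pull-back of $\Theta$ to any $\P^1$-bundle, avoid the preimage of $Y$.
\item A sequence $\Theta$ on $X\times X$ avoids $F_m^{-1}(Y)$ if and only if
$(F_m)_*\Theta$ avoids $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) and the direct implications in (2) and (3) follow from the
definition and \L ojasiewicz's inequality. For the converse in (2), take
K\"ahler forms as references, with $\pi^*\omega_M\le\omega_{M'}$. If $v$ is a
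potential of $Y$, then $v\circ\pi$ is a potential of $\pi^{-1}(Y)$ and
\[
\omega_{M'}+dd^c(v^K\circ\pi)\le\omega_{M'}+\pi^*(\omega_M+dd^cv^K).
\]
We expand the pairing and apply Lemma \ref{l:criterion}. In the two special
cases, the push-forwards are bounded by multiples of $\omega_M^j\wedge\Theta$.
For (3), the identity $F_m^*\tau=d^m\tau$ gives
$\la v^K[s+1]\ra_{(F_m)_*\Theta}=d^{m(s+1)}\la d^{-m}v^K\circ F_m[s+1]\ra_\Theta$.
\end{proof}

\subsection{Avoiding the diagonal}
We use the classical ruled join. Let $\P:=\P^{2k+1}$, with coordinates $[w:z]$
and Fubini--Study form $\omega'$, and let $\Delta':=\{w=z\}$. The blow-up
$\hat\P$ of $\P$ along $\{w=0\}\cup\{z=0\}$ is a $\P^1$-bundle
$\pi=(\pi_w,\pi_z)\colon\hat\P\to X\times X$, and $\pi$ maps $\Delta'$
isomorphically onto $\Delta$. We denote by $J\Theta$ the image of $\pi^*\Theta$
in $\P$. The function $\psi':=\log\big(|w-z|/\sqrt2|(w,z)|\big)$ is a potential
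of $\Delta'$, and $(\omega'+dd^c\psi')^{k+1}=[\Delta']$.

\begin{lemma}\label{l:join}
A sequence $\Theta$ avoids $\Delta$ if and only if $J\Theta$ avoids $\Delta'$.
Moreover, $T_w\wedge\Theta$ avoids $\Delta$ if and only if $T_z\wedge\Theta$
does.
\end{lemma}

\begin{proof}
The direct implication follows from Lemma \ref{l:functorial}. Conversely, let
$\alpha=\tau_u$ be tame. For $C$ large,
\[
\alpha':=dd^c\max\big(u+G(w)+G(z),\,2\log|(w,z)|-CK\big)
\]
is tame on $\P$ and equal to $\pi^*\alpha$ near $\Delta'$. Set
$\beta:=\omega'+dd^c\max(\psi',-\eps K/2)$. The fibre over a point of
$\Delta(\eps)$ is a line passing within $O(e^{-\eps K})$ of $\Delta'$. On this
line, $\beta$ has mass $1$, and its mass outside $\Delta'(\eps/3)$ is $o(1)$.
Hence, for $n$ large,
\[
\int_{\Delta(\eps)}\alpha^s\wedge\Theta\le
2\int_{\Delta'(\eps/3)}\beta\wedge\alpha'^s\wedge J\Theta\to0 .
\]

For $C$ large, $T':=dd^c\max(G(w),\log|(w,z)|-C)$ has continuous potentials on
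$\P$ and equals $\pi^*T_w$ near $\Delta'$. So $T_w\wedge\Theta$ avoids $\Delta$
if and only if $T'\wedge J\Theta$ avoids $\Delta'$. By (E3), this means that
$\omega'\wedge J\Theta$ avoids $\Delta'$, a condition symmetric in $w$ and $z$.
\end{proof}

Fix a smooth convex function $\chi$ with $\chi(x)=0$ for $x\le-1$ and
$\chi(x)=x$ for $x\ge1$. For $t\geq 1$, set $\psi'_t:=\chi(\psi'+t)-t$ and
\[
\beta_t:=\omega'+dd^c\psi'_t,\qquad
\Gc_t:=-\psi'_t\sum_{j=0}^k\beta_t^j\wedge\omega'^{k-j}.
\]
Let $\Gc$ be the Levine form, defined in the same way with $\psi'$. Then
$dd^c\Gc_t=\omega'^{k+1}-\beta_t^{k+1}$ and $dd^c\Gc=\omega'^{k+1}-[\Delta']$.
Outside the $Ce^{-t}$-neighbourhood of $\Delta'$, we have $\beta_t^{k+1}=0$ and
$\Gc_t=\Gc$. The forms $\Gc_t$ and $\Gc$ are $O(r^{-2k}(1+|\log r|))$ uniformly
in $t$, where $r$ is the distance to $\Delta'$. The fibres of $\pi_w$ and
$\pi_z$ have dimension $k+1$ and are transversal to $\Delta'$. So $\Gc$ is
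integrable on these fibres, and the $L^1$ norm of $\Gc-\Gc_t$ on them is
$O(e^{-t})$.

For $S\in\Cc_p$, define the smooth form
$\reg_tS:=(\pi_z)_*(\beta_t^{k+1}\wedge\pi_w^*S)\in\Cc_p$. The above gives
\begin{equation}\label{e:reg}
\|\reg_tS\|_\infty\le e^{Ct},\qquad
|\la S-\reg_tS,\Phi\ra|\le Ce^{-t}\|\Phi\|_{\Cc^2}.
\end{equation}
For $S$ smooth, define $U_S:=(\pi_z)_*(\Gc\wedge\pi_w^*S)$. This is a positive
form of bounded mass. By unitary equivariance, it is smooth and
$dd^cU_S=\omega^p-S$. For a $(p-1)$-current $R$, we set
$\Uc(S,R):=\int U_S\wedge R$. Up to sign, this is a super-potential in the
sense of \cite{DS09}. By Stokes' formula, $\Uc(S,T^{q+1})$ is bounded
independently of $S$. Similarly, for $u_i\in\Pc$ and
$R=T_{u_1}\wedge\dots\wedge T_{u_j}\wedge T^{q+1-j}$,
\begin{equation}\label{e:super}
\la u_1,\dots,u_j\ra_{L^nS}-\la u_1,\dots,u_j\ra_{L^n\omega^p}
=d^{-n}\big(\Uc(S,\Lambda^nR)-\Uc(S,T^{q+1})\big).
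\end{equation}

\begin{lemma}\label{l:super}
Let $S_n\in\Cc_p$ be smooth and let $R_n$ be $(p-1)$-currents.
\begin{enumerate}
\item We have $\Uc(S_n,R_n)\le C(1+\log^+\|S_n\|_\infty)\|R_n\|$.
\item If $\Uc(S_n,R_n)=o(K_n)$, then $S_n\otimes R_n$ avoids $\Delta$. The
converse holds if $\|S_n\|_\infty\le e^{CK_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Uc(S,R)=\int\Gc\wedge J(S\otimes R)$. Replacing $\Gc$ by $\Gc_t$, we
get
\[
\big|\Uc(S,R)-\la\max(\psi',-t)[k+1]\ra_{J(S\otimes R)}\big|
\le C(1+e^{-t}\|S\|_\infty)\|R\| .
\]
The pairing is $O(t)$ and increases with $t$. We take
$t=1+\log^+\|S\|_\infty$ for (1). For (2), we let $t\to\infty$ or take $t=CK$,
and we apply Lemmas \ref{l:criterion} and \ref{l:join}.
\end{proof}

We record two consequences. Let $\Omega\in\Cc_j$ be smooth, $\Theta$ a
$j$-current of mass $1$ and $u\in\Pc$. Stokes' formula and (1) give
\begin{equation}\label{e:fmt}
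\Big|\int u\,(\Omega-T^j)\wedge\Theta\Big|\le C(1+\log^+\|\Omega\|_\infty).
\end{equation}
If $\Gamma_n$ are $s$-currents with $s<k$, then $\omega^{s+1}\otimes\Gamma_n$
avoids $\Delta$. By (E3),
\begin{equation}\label{e:Tavoids}
T^j\otimes\Gamma_n\text{ avoids }\Delta\text{ for all }j>s .
\end{equation}

\begin{lemma}\label{l:regavoids}
Suppose that $S_n\otimes R_n$ avoids $N\subset X\times X$. Then, for every
$A>0$ and every effective cycle $V$ of $X$, the sequence
$(\reg_{AK_n}S_n\wedge[V])\otimes R_n$ avoids $N$.
\end{lemma}

\begin{proof}
We work on $\hat\P\times X$ and call $x$ the last coordinate. The form
$\beta_{AK}$ is tame. By Lemma \ref{l:functorial}, the current
$\beta_{AK}^{k+1}\wedge\big(\pi^*(S\otimes[V])\otimes R\big)$ avoids
$\{(w,x)\in N\}$. On its support we have $\dist(w,z)\le Ce^{-AK}$, so it also
avoids $\{(z,x)\in N\}$. Its push-forward by $(z,x)$ is the current in the
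statement.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

The operator $L$ is continuous and fixes $T^p$, and $o_{n+1}\ge o_n$. So the
assertions of Theorem \ref{t:main} do not change if $f$ is replaced by an
iterate. We assume from now on that $f^{-1}(E)=E$ for every exceptional variety
$E$. The core of the proof is the following statement.

\begin{proposition}\label{p:core}
Let $p<k$ and let $\Sc\subset\Cc_p$ be a non-empty compact set such that
\begin{itemize}
\item[\bf(S1)] $L(\Sc)=\Sc$;
\item[\bf(S2)] $S\wedge T=T^{p+1}$ for all $S\in\Sc$;
\item[\bf(S3)] every $S\in\Sc$ avoids the fully attracting exceptional
varieties of dimension less than $p$.
\end{itemize}
Then $\Sc=\{T^p\}$.
\end{proposition}

We fix such a set $\Sc$ until the end of Section \ref{ss:small}. By (S2),
\eqref{e:Tavoids} and Lemma \ref{l:join},
\begin{equation}\label{e:hor}
T_z\wedge(S_n\otimes\Gamma_n)\text{ avoids }\Delta
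\quad\text{if $S_n\in\Sc$ and the $\Gamma_n$ are $s$-currents with $s\le p$.}
\end{equation}

\subsection{Pull-backs of regularized currents}
A smooth real $(q,q)$-form $\Phi$ has \emph{size $K\ge1$, with constant $B$},
if $\|\Phi\|_{\Cc^2}\le e^{BK}$ and $\pm\Phi\le B\Omega$ for some smooth
$\Omega\in\Cc_q$ with $\|\Omega\|_\infty\le e^{BK}$.

\begin{lemma}\label{l:cost}
Given $\eps,B>0$, there is $A>0$ with the following property. If $S\in\Sc$,
$\Phi$ has size $K$ with constant $B$, and $d^mK$ is large enough in terms of
$\eps$ and $B$, then
\[
|\la L^m(S-\reg_{Ad^mK}S),\Phi\ra|\le\eps .
\]
\end{lemma}

\begin{proof}
Let $P$ be a constant multiple of the Jacobian determinant of $\tilde f$,
chosen so that $\lambda:=g-u_P\ge0$. The function $\lambda$ is smooth outside
the critical set. The function $\xi:=u_P$ is $T$-p.s.h.\ and
$\xi\le-\lambda$. Set $H:=A_1d^mK$, where $A_1\geq1$ will be large. The
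constants $C,C_0$ below do not depend on $A_1$, $m$, $K$.

Let $\chi_m$ be the composition of $H^{-1}\sum_{j<m}\lambda\circ f^j$ with a
fixed cut-off function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. On
the support of $\chi_m$, the Jacobian of $f^m$ is at least $e^{-CH}$. The
derivatives of order at most $3$ of $\chi_m$ and of the local inverses of $f^m$
are then at most $e^{CH}$. Hence $f^m_*(\chi_m\Phi)$ is smooth, with $\Cc^2$
norm at most $e^{C_0H}$. Set $A:=(C_0+1)A_1$ and $S^\sharp:=\reg_{Ad^mK}S$. By
\eqref{e:reg},
\[
|\la L^m(S-S^\sharp),\chi_m\Phi\ra|\le Ce^{-H}.
\]

It remains to bound the mass of $L^mS'\wedge\Omega$ on $\{\chi_m\ne1\}$, for
$S'=S$ and $S'=S^\sharp$. The function
$u:=d^{-m}\max(\sum_{j<m}\xi\circ f^j,-H)$ belongs to $\Pc$ and equals $-A_1K$
on this set. Put $\nu:=S'\wedge T^q$. By \eqref{e:fmt}, the mass is at most
\begin{equation}\label{e:badmass}
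\frac1{A_1K}\Big(CK+\int|u|\,d(L^m\nu)\Big)
\le\frac C{A_1}+\sum_{i=1}^m\int\min\Big(1,\frac{|\xi|}H\Big)\,d(L^i\nu).
\end{equation}
For $S'=S$ we have $\nu=T^k$, and the sum is at most $Cm/H\le C/A_1$.

Now take $S'=S^\sharp$. The function $\xi_i:=d^{-ki}f^i_*\xi$ has the same
integral as $\xi$ with respect to $T^k$, and $d^i\xi_i$ is $T$-p.s.h. We apply
\eqref{e:fmt} to the truncations of $d^i\xi_i$, with $\Omega=S^\sharp$ and
$\Theta=T^q$. This gives
$\int|\xi|\,d(L^i\nu)=\int|\xi_i|\,d\nu\le C+Cd^{-i}H$. So the terms with
$i>i_0$ in \eqref{e:badmass} contribute at most $C/A_1+Cd^{-i_0}$. Fix $A_1$
and $i_0$ large. As $d^mK\to\infty$, we have $H\to\infty$ and $\nu\to T^k$
uniformly in $S$. Since $T^k$ has no mass on the critical set, the terms with
$i\le i_0$ tend to $0$.
\end{proof}

\begin{lemma}\label{l:conv}
Let $S,S_n\in\Sc$ with $L^nS_n=S$. Let $\Phi_n$ have size $K_n\ge1$ with a
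fixed constant, and let $R_n$ be $(p-1)$-currents with
$\pm K_n\,dd^c\Phi_n\le R_n$. If $S_n\otimes\Lambda^nR_n$ avoids $\Delta$ at
the scale $d^nK_n$ along a subsequence, then $\la S-T^p,\Phi_n\ra\to0$ along
this subsequence.
\end{lemma}

\begin{proof}
Fix $\eps$ and let $S_n^\sharp:=\reg_{Ad^nK_n}S_n$ be as in Lemma \ref{l:cost}.
By Lemmas \ref{l:regavoids} and \ref{l:super},
\[
|\la L^n(S_n^\sharp-\omega^p),\Phi_n\ra|
=d^{-pn}\Big|\int U_{S_n^\sharp}\wedge f^n_*dd^c\Phi_n\Big|
\le\frac{\Uc(S_n^\sharp,\Lambda^nR_n)}{d^nK_n}\to0 .
\]
As $L^n\omega=T+d^{-n}dd^c(g\circ f^n)$, we also have
$\la L^n\omega^p-T^p,\Phi_n\ra=O(d^{-n})$. Hence
$\limsup|\la S-T^p,\Phi_n\ra|\le\eps$.
\end{proof}

Our test forms are built as follows. Let $N$ be an analytic subset of $X$ or of
$X\times X$. In the second case, $\omega$ stands for $\omega_w+\omega_z$. Take
generators $P_i$ of the ideal sheaf of $N$, of degree $D$ in each group of
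variables, with pointwise Fubini--Study norms $\|P_i\|$. Set
\begin{equation}\label{e:smooth}
\varphi_K:=\frac1{2D}\log\Big(\sum\|P_i\|^2+e^{-2DK}\Big),\qquad
\Psi_K:=-\frac{\varphi_K}K\sum_{j=0}^s(\omega+dd^c\varphi_K)^j\wedge\omega^{s-j}.
\end{equation}
The derivatives of $\varphi_K$ of any given order are bounded by $e^{CK}$. Let
$v$ be a potential of $N$. By (E1) and (E3), for $s$-currents $\Theta$ the
numbers $\la\Theta,\Psi_K\ra$ and $K^{-1}\la v^K[s+1]\ra_\Theta$ are comparable
up to $O(1/K)$.

\subsection{Subvarieties of dimension at least $p$}
Let $S_n\in\Sc$ and let $R_n$ be $(p-1)$-currents. We call $S_n\otimes R_n$
\emph{admissible}, at a given scale, if it avoids $\Delta_Y$ for every analytic
set $Y$ with $\dim Y<p$.

\begin{proposition}\label{p:large}
Every admissible sequence avoids $\Delta$.
\end{proposition}

We need two lemmas.

\begin{lemma}\label{l:orbit}
Let $Y$ be irreducible. There is an analytic set $Y_\infty$, whose components
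are cyclically permuted by $f$, which contains $f^i(Y)$ for all large $i$ and
has the following property. If $\Sigma\subset Y_\infty$ is analytic and nowhere
dense, then $\{i: f^i(Y)\subset\Sigma\}$ has density zero.
\end{lemma}

\begin{proof}
The Zariski closure of $\bigcup_{j\ge i}f^j(Y)$ is a fixed set $Y_\infty$ for
$i$ large, and $f(Y_\infty)=Y_\infty$. The cycle of a component containing
$f^i(Y)$ contains all later images, so it is equal to $Y_\infty$.

For a continuous self-map of a Noetherian space, the set of times at which an
orbit visits a closed set is a finite union of arithmetic progressions and of a
set of density zero \cite{BGT15}, see also \cite{Gig14}. We apply this to the
space of irreducible subvarieties of $X$. An infinite progression would force
$Y_\infty$ to lie in finitely many images of $\Sigma$, which is impossible for
dimension reasons.
\end{proof}

\begin{lemma}\label{l:lift}
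The sequence $LS_n\otimes R_n$ avoids $\Delta_{f^{-1}(Y)}$ if and only if
$S_n\otimes\Lambda R_n$ avoids $\Delta_Y$.
\end{lemma}

\begin{proof}
The current $(F_1)_*(LS\otimes R)$ is a constant multiple of
$S\otimes\Lambda R$. So the second condition implies the first by Lemma
\ref{l:functorial}.

Conversely, let $\alpha$ be tame and set
$\sigma:=(\mathrm{id}\times f)^*\alpha^{k-1}\wedge(S\otimes R)$. Then
\[
(\mathrm{id}\times f)_*\sigma=\alpha^{k-1}\wedge(S\otimes f_*R),\qquad
(f\times\mathrm{id})^*\sigma=F_1^*\alpha^{k-1}\wedge(f^*S\otimes R).
\]
The fibres of $f$ vary H\"older continuously \cite[Section 4]{DS10}. So, given
$\eps$, there is $\eps'>0$ such that, whenever $(w',f(z))\in\Delta_Y(\eps)$ and
$n$ is large, some $w\in f^{-1}(w')$ satisfies
$(w,z)\in\Delta_{f^{-1}(Y)}(\eps')$. Hence the mass of the first measure on
$\Delta_Y(\eps)$ is at most that of the second on $\Delta_{f^{-1}(Y)}(\eps')$.
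\end{proof}

\begin{proof}[Proof of Proposition \ref{p:large}]
We show by induction on $l$ that all admissible sequences avoid $\Delta_Y$ when
$\dim Y\le l$. Let $l\ge p$, and suppose that an admissible sequence
$S_n\otimes R_n$ does not avoid $\Delta_Y$, where $Y$ is irreducible of
dimension $l$.

For each $m$, we can write $S_n=L^mS_n'$ with $S'_n\in\Sc$. By Lemma
\ref{l:lift}, $S_n'\otimes\Lambda^mR_n$ is admissible and does not avoid
$\Delta_{f^m(Y)}$. So we can assume that $Y\subset Y_\infty$ and that $Y$
contains a smooth point of $Y_\infty$. Let $W$ be the component of $Y_\infty$
containing $Y$. Set $h:=\dim W\ge p$ and $c:=k-h\le q$. Generic polynomials
$P_1,\dots,P_c$ of large degree vanishing on $W$ cut out a cycle $[W]+[W']$ of
dimension $h$, with $Y\not\subset W'$. We scale them so that $u_{P_i}\le0$. By
taking a maximum, we choose a potential $v$ of $\Delta_Y$ such that $v\ge\psi$
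and $v\ge u_{P_i}(w)$ for all $i$.

Below, $m$ is fixed and $n\to\infty$. The positive constants $\eta_i$ and $C$
do not depend on $m$, whereas the error terms may.

\smallskip\noindent\emph{Step 1: regularization.}
Let $\Psi_K$ be as in \eqref{e:smooth} for $N=\Delta_Y$ and $s=k-1$. Passing to
a subsequence, we have $\la S\otimes R,\Psi_K\ra\ge2\eta_0$. The push-forward
of $\Psi_K\wedge R(z)$ to the first factor is a form of size $K$, with a fixed
constant. Lemma \ref{l:cost} gives $A$ such that the smooth form
$\tilde S:=L^m(\reg_{Ad^mK}S')$ satisfies
$\la\tilde S\otimes R,\Psi_K\ra\ge\eta_0$ for $n$ large. Thus
\begin{equation}\label{e:lower}
\la v^K[k]\ra_{\tilde S\otimes R}\ge\eta_1K .
\end{equation}
For an effective cycle $V$, set $\Theta_V:=(\tilde S\wedge[V])\otimes R$. Then
$(F_m)_*\Theta_V$ is a constant multiple of
$(\reg_{Ad^mK}S'\wedge f^m_*[V])\otimes\Lambda^mR$. The induction hypothesis,
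\eqref{e:hor} and Lemmas \ref{l:regavoids}, \ref{l:join} and
\ref{l:functorial}(3) show that
\begin{equation}\label{e:two}
\Theta_V\text{ avoids }\Delta_{Y'}\text{ if }\dim Y'<l,\qquad
\tau\wedge\Theta_V\text{ avoids }F_m^{-1}(\Delta).
\end{equation}

\smallskip\noindent\emph{Step 2: restriction to $W$.}
We claim that
\begin{equation}\label{e:lowerW}
\la v^K[h]\ra_{\Theta_W}\ge\eta_1K-o(K).
\end{equation}
This is \eqref{e:lower} if $c=0$. Otherwise, let $u_i:=u_{P_i}^{t_i}(w)$ with
$t_i\ge K$. By (E1), (E2) and (E4),
\[
\eta_1K\le C\la u_1,\dots,u_c\ra_{\tilde S}+
\la v^K[h]\ra_{\tau_{u_1}\wedge\dots\wedge\tau_{u_c}\wedge(\tilde S\otimes R)} .
\]
We estimate the first term by \eqref{e:super}. The pairing with respect to
$L^m\omega^p$ is bounded, because the $P_i$ form a regular sequence. Since
$c\le q$, the remaining contribution is at most
$\Uc(\reg_{Ad^mK}S',T\wedge\Gamma)$ for a $p$-current $\Gamma$ of mass $1$. By
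\eqref{e:hor} and Lemmas \ref{l:regavoids} and \ref{l:super}, this is $o(K)$
for every sequence $\Gamma_n$, hence uniformly in the $t_i$.

Now let the $t_i$ tend to infinity one after the other. Then $\tau_{u_i}$ tends
to $T_z+[P_i=0]/\deg P_i$. So the current in the second term tends to a current
bounded by $\Theta_W+\Theta_{W'}$ plus finitely many currents
$T_z^j\wedge\Theta_V$ with $j\ge1$. The latter avoid $\Delta_Y$ by
\eqref{e:two}. So does $\Theta_{W'}$, which is supported on $W'\times X$ and
avoids $\Delta_{Y\cap W'}$. This proves \eqref{e:lowerW}.

\smallskip\noindent\emph{Step 3: counting preimages.}
As $f^m$ is Lipschitz, the function $\psi_m:=d^{-m}\psi^K\circ F_m\in\Pc$
satisfies $\psi_m\le d^{-m}v^K+O(1)$. Set
$\sigma:=F_m^*(\tau_{\psi^K})^{h-1}\wedge\Theta_W$. By (E1), (E2) and the
second part of \eqref{e:two},
\begin{equation}\label{e:upper}
\la v^K[h]\ra_{\Theta_W}\le d^{m(h-1)}\la\psi_m[h-1],v^K\ra_{\Theta_W}+O(1)
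=\int|v^K|\,d\sigma+o(K).
\end{equation}
The measure $d^{pm}\sigma$ is the pull-back by $f^m|_W\times\mathrm{id}$ of
\[
(\mathrm{id}\times f^m)^*(\tau_{\psi^K})^{h-1}\wedge
\big((\reg_{Ad^mK}S'\wedge[f^m(W)])\otimes R\big).
\]
As $R$ is a $(p-1)$-current, a computation in cohomology shows that this
measure has mass at most $Cd^{(p-1)m}$. Therefore, for every continuous
$\vartheta\ge0$,
\begin{equation}\label{e:count}
\int\vartheta\,d\sigma\le Cd^{-m}\sup_{w',z}
\sum_{w\in W\cap f^{-m}(w')}\vartheta(w,z),
\end{equation}
where the points are counted without multiplicity.

Let $\Sigma\subset Y_\infty$ be a nowhere dense analytic set outside which
$f|_{Y_\infty}$ is locally injective. Let $I$ be the set of $j<m$ with
$f^j(Y)\subset\Sigma$, and set
\[
M_m:=d^{k|I|},\qquad Y_1:=Y\cap\bigcup_{j<m,\ j\notin I}f^{-j}(\Sigma).
\]
Then $\dim Y_1<l$, and $M_m=e^{o(m)}$ by Lemma \ref{l:orbit}. For $x\in Y$, let
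$r(x)\le1$ be the largest radius such that $f^m$ is at most $M_m$-to-one on
$W\cap B(x,r(x))$. This function is semi-algebraic, $1$-Lipschitz, and positive
outside $Y_1$. By \L ojasiewicz's inequality,
$r(x)\ge b^{-1}\dist(x,Y_1)^b$ for some $b\geq1$ depending on $m$.

Fix $\eps>0$ and $0<\eps'<\eps/4b$. Take a continuous $0\le\vartheta\le1$ which
equals $1$ on $\Delta_Y(\eps)\setminus\Delta_{Y_1}(\eps')$ and vanishes outside
$\Delta_Y(\eps/2)\setminus\Delta_{Y_1}(2\eps')$. For $n$ large and $z$ fixed,
all the points $w$ with $\vartheta(w,z)\neq0$ lie in a single ball $B(x,r(x))$.
So \eqref{e:count} gives $\int\vartheta\,d\sigma\le CM_md^{-m}$. By
\eqref{e:two}, $\sigma(\Delta_{Y_1}(\eps'))\to0$. Outside $\Delta_Y(\eps)$ we
have $|v^K|\le a\eps K+a$, and the mass of $\sigma$ is bounded. Letting
$n\to\infty$ and then $\eps\to0$ in \eqref{e:lowerW} and \eqref{e:upper}, we
obtain $\eta_1\le CM_md^{-m}$. This is false for $m$ large.
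\end{proof}

\subsection{Subvarieties of dimension less than $p$}\label{ss:small}

\begin{proposition}\label{p:small}
Every $S\in\Sc$ avoids every analytic set of dimension less than $p$.
\end{proposition}

For a $(p-1)$-current $\Gamma$ and $y\in X$, set
$\Pi^H_\Gamma(y):=\la\psi^H(y,\cdot)[p]\ra_\Gamma$. This is a truncated version
of Skoda's potential of $\Gamma$. Set also
$u_{n,y}:=d^{-n}\psi(y,f^n(\cdot))$. For every measure $\kappa$, we have
\begin{equation}\label{e:skoda}
\la\psi^H[p]\ra_{\kappa\otimes\Gamma}=\int\Pi_\Gamma^H\,d\kappa,\qquad
\Pi^{d^nK}_{\Lambda^nR}(y)=d^n\la u_{n,y}^K[p]\ra_R .
\end{equation}

\begin{lemma}\label{l:skoda}
Let $Y$ be irreducible of dimension $l<p$, and not a fully attracting
exceptional variety. Let $\varphi_K$ be as in \eqref{e:smooth} for $N=Y$, and
set $R_K:=\omega^{q+1}+(\omega+dd^c\varphi_K)^{q+1}$. There are numbers
$\rho_n\geq0$ with $\liminf\rho_n=0$, constants $C_n\geq1$ and analytic sets
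$V_n$ of dimension less than $l$ such that, for all $y\in X$ and $K\ge1$,
\[
\Pi^{d^nK}_{\Lambda^nR_K}(y)\le\rho_nd^nK+C_n\big(1+|\log\dist(y,V_n)|\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: mixed multiplicities.}
Let $c:=k-l$ and let $y_0$ be a general point of $f^n(Y)$. Take generic linear
forms $\ell_1,\dots,\ell_p$ vanishing at $y_0$, and generic combinations
$Q_1,\dots,Q_q$ of the generators $P_i$ in \eqref{e:smooth}. As $l<p$, the only
common zero of the $\ell_i$ on $f^n(Y)$ is $y_0$. So the system
\begin{equation}\label{e:system}
\ell_1\circ\tilde f^n=\dots=\ell_p\circ\tilde f^n=Q_1=\dots=Q_q=0
\end{equation}
has finitely many solutions. Those on $Y$ are the points
$x\in Y\cap f^{-n}(y_0)$. Let $N_n$ be the sum of their multiplicities. We
claim that $\liminf d^{-pn}N_n=0$.

Near such a point $x$, the first $l$ equations define a manifold of dimension
$c$ transversal to $Y$. On this manifold, the $P_i$ generate the maximal ideal
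$\mathfrak m$ of $x$, and the pull-back of the maximal ideal of $y_0$ is an
$\mathfrak m$-primary ideal $\mathfrak a$. Let $e_j(x)$ be the mixed
multiplicity, that is, the colength of the ideal spanned by $j$ generic
elements of $\mathfrak a$ and $c-j$ generic elements of $\mathfrak m$. Then
$e_0=1$, $e_1=o_n(Y)$, $e_c$ is the local degree of $f^n$ at $x$, and $e_{p-l}$
is the multiplicity of $x$ in \eqref{e:system}. Teissier's inequalities state
that $e_j^2\le e_{j-1}e_{j+1}$, see \cite[Section 1.6.B]{Laz04}. Hence
\[
a_j:=d^{-(l+j)n}\sum_xe_j(x),\qquad 0\le j\le c,
\]
is a log-convex sequence. We have
\[
a_0=\frac{\deg Y}{\deg f^n(Y)},\qquad a_1=a_0\,d^{-n}o_n(Y),\qquad
a_{p-l}=d^{-pn}N_n,\qquad a_c\le1 .
\]

Suppose that $a_{p-l}$ is bounded away from $0$. Since $0<p-l<c$, and $a_0$ and
$a_c$ are bounded, all the $a_j$ are then bounded away from $0$. So the degrees
of the $f^n(Y)$ are bounded and $\inf d^{-n}o_n(Y)>0$. The number $a_c$ is the
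proportion of $f^{-n}(y_0)$, counted with multiplicity, which lies on $Y$. It
is the product of the corresponding proportions for the maps
$f^i(Y)\to f^{i+1}(Y)$, $i<n$. Each of these is either $1$ or at most
$1-d^{-k}$. Since $f$ is open, it follows that $f^{-1}(f^{i+1}(Y))=f^i(Y)$ for
all large $i$.

Let $h:=\dim Y_\infty$ and let $b$ be a multiple of the period of its
components. By Lemma \ref{l:orbit}, for some large $i$ a general point of
$f^{i+b}(Y)$ has at least $d^{hb}$ distinct preimages by $f^b$ in $Y_\infty$.
They all lie on $f^i(Y)$, where $f^b$ has degree at most $d^{lb}\deg f^i(Y)$.
As $b$ is arbitrarily large, we get $h=l$. So the $f^i(Y)$, for $i$ large, are
the components of $Y_\infty$. Hence $Y_\infty$ is totally invariant, and $Y$ is
one of its components. Thus $Y$ is exceptional and fully attracting. This
contradiction proves the claim.

\smallskip\noindent\emph{Step 2: resultants.}
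Let $B_0,\dots,B_k$ be homogeneous polynomials of degrees $D_i$ without common
zero, and let $u_i\in\Pc$ satisfy $u_i\ge u_{B_i}$. We use the classical
relation between the pairing and the resultant, in the form
\begin{equation}\label{e:res}
\la u_0,\dots,u_k\ra_{[X]}\le
-\frac{\log|\Res(B_0,\dots,B_k)|}{D_0\cdots D_k}+C(D_0,\dots,D_k).
\end{equation}
To see this, bound the left-hand side by the supremum of
$\la u_{B_0}^{t_0},\dots,u_{B_k}^{t_k}\ra_{[X]}$. This supremum is finite and
symmetric. It depends on $B_k$ only through the term
$-(D_0\cdots D_k)^{-1}\sum\log|B_k(x)|$, where $x$ ranges over the common zeros
of the other $B_i$, with multiplicity. By Poisson's formula, the resultant is
$\prod B_k(x)$ times a non-zero factor independent of $B_k$. So the supremum
differs from the first term on the right of \eqref{e:res} by a quantity which
is constant in each $B_i$, hence constant.

Now let $A_1,\dots,A_p$ be linear forms on $\bigwedge^2\C^{k+1}$, let
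$Q_0,\dots,Q_q$ be combinations of the $P_i$, and let $Q$ be homogeneous of
degree $D$. Denote by $\mathbf a$ the vector of all these data, and write
\[
\Res\big(A_1(y\wedge\tilde f^n),\dots,A_p(y\wedge\tilde f^n),
Q_1,\dots,Q_q,Q_0+tQ\big)=\sum_jr_j(y,\mathbf a)\,t^j .
\]
Let $V_n$ be the algebraic set of points $y$ such that $r_j(y,\cdot)\equiv0$
for all $j\le N_n$. By Poisson's formula, for $\mathbf a$ generic the order of
this polynomial at $t=0$ is $0$ if $y\notin f^n(Y)$, and $N_n$ if $y=y_0$. So
$V_n\subsetneq f^n(Y)$ and $\dim V_n<l$.

Take $|y|=1$ with $y\notin V_n$. By the inequalities of Cauchy and
\L ojasiewicz, there are $|\mathbf a|\le1$ and $|t|\le e^{-DK}$ for which the
resultant has modulus at least $C_n^{-1}e^{-DKN_n}\dist(y,V_n)^{C_n}$. Up to
additive constants independent of $y$ and $K$, \eqref{e:res} applies with $p$
functions equal to $u_{n,y}^K$ and $q+1$ functions equal to $\varphi_K+g$. By
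(E1), the same bound holds with $g$ in place of $\varphi_K+g$. By (E2) and
\eqref{e:skoda}, the lemma follows with $\rho_n:=2d^{-pn}N_n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:small}]
We argue by induction on the dimension. Let $Y$ be irreducible of dimension
$l<p$. By (S3), we can assume that Lemma \ref{l:skoda} applies. We restrict to
a subsequence along which $\rho_n\to0$. Write $S=L^nS_n$ with $S_n\in\Sc$.

For each fixed $n$, the current $S_n$ avoids $V_n$ by the induction hypothesis.
So we can choose $K_n\ge nC_n$ such that, with $H_n:=d^nK_n$, the following
holds: for every $u\in\Pc$ with $u\ge-H_n$, the measure $T_u^q\wedge S_n$ has
mass at most $1/n$ on $\{\dist(\cdot,V_n)<e^{-H_n/(nC_n)}\}$. Set
$\Gamma_n:=\Lambda^nR_{K_n}$. As $\Pi^{H_n}_{\Gamma_n}\le2pH_n$, Lemma
\ref{l:skoda} gives, uniformly in such $u$,
\begin{equation}\label{e:small}
\int\Pi^{H_n}_{\Gamma_n}\;T_u^q\wedge S_n=o(H_n).
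\end{equation}

We check that $\Theta:=S_n\otimes\Gamma_n$ is admissible at the scale $H=H_n$.
Let $\dim Y'<p$ and let $v$ be a potential of $Y'$. Then
$\zeta:=\max(\psi,v(w))$ is a potential of $\Delta_{Y'}$. By (E1), (E2) and
(E4),
\[
\la\zeta^H[k]\ra_\Theta\le
C\la v^H[q]\ra_{S_n}+\la\psi^H[p]\ra_{(T_{v^H}(w)+T_z)^q\wedge\Theta}.
\]
By (S2), the first pairing equals $\la v^H[q]\ra_{[X]}$, which is bounded by
\eqref{e:bounded}. In the second, the terms containing $T_z$ are $o(H)$ by
\eqref{e:hor}. The remaining term is $o(H)$ by \eqref{e:skoda} and
\eqref{e:small}. So $\Theta$ is admissible, and it avoids $\Delta$ by
Proposition \ref{p:large}.

The form $\Psi_{K_n}$ of \eqref{e:smooth}, with $N=Y$ and $s=q$, has size $K_n$
and satisfies $\pm K_n\,dd^c\Psi_{K_n}\le R_{K_n}$. Lemma \ref{l:conv} gives
$\la S-T^p,\Psi_{K_n}\ra\to0$. By \eqref{e:bounded},
$\la T^p,\Psi_{K_n}\ra\to0$. Hence $S$ avoids $Y$.
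\end{proof}

\begin{proof}[End of the proof of Proposition \ref{p:core}]
Take $S\in\Sc$ and write $S=L^nS_n$ with $S_n\in\Sc$. Let $\dim Y<p$ and let
$v$ be a potential of $Y$. By Proposition \ref{p:small} and \eqref{e:concave},
the continuous functions $S'\mapsto K^{-1}\la v^K[q+1]\ra_{S'}$ decrease to $0$
on $\Sc$. By Dini's theorem, they do so uniformly. So $(S_n)$ avoids $Y$ at the
scale $d^n$.

By Lemma \ref{l:functorial}, the sequence $S_n\otimes\Lambda^n\omega^{q+1}$ is
then admissible. It avoids $\Delta$ by Proposition \ref{p:large}. Lemma
\ref{l:conv}, with $K_n=1$ and any fixed smooth real form $\Phi$, gives
$\la S-T^p,\Phi\ra=0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:main}}
Let $E$ be a fully attracting exceptional variety of codimension $c$, and let
$v$ be a potential of $E$. If $P$ vanishes on $E$, the $T$-p.s.h.\ functions
$d^{-n}u_P\circ f^n$ are uniformly bounded above. Their Lelong numbers at all
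points of $E$ are uniformly bounded away from $0$. So, by the Schwarz lemma,
there are $0<t\le1$ and $C$ such that
\begin{equation}\label{e:schwarz}
d^{-n}v\circ f^n\le tv+C\quad\text{for all }n .
\end{equation}
The implication (1)$\Rightarrow$(2) is clear.

\begin{proof}[Proof of {\rm(3)}$\Rightarrow${\rm(1)} and of the uniformity]
Let $\mathcal K\subset\Cc_p$ be a compact set of currents satisfying (3). We
argue by induction on $q$. If $q=0$, the measures in $\mathcal K$ have
uniformly small mass on small neighbourhoods of $\Ec$, and Theorem
\ref{t:points} applies.

Let $q\ge1$, and let $\Sc$ be the set of all limits of sequences $L^{n_i}S_i$,
with $S_i\in\mathcal K$ and $n_i\to\infty$. It is compact and satisfies (S1).
By Lemma \ref{l:proper}, the currents $S\wedge T$ with $S\in\mathcal K$ form a
compact set and satisfy (3). So the induction hypothesis gives (S2).

Let $E$ be fully attracting with $\dim E<p$. By \eqref{e:schwarz} and (E1),
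\[
t^{q+1}\la v^K[q+1]\ra_{L^nS}\le
\big\la(d^{-n}v\circ f^n)^K[q+1]\big\ra_{L^nS}+C'
=d^{-n}\la v^{d^nK}[q+1]\ra_S+C'.
\]
For $K$ fixed, the right-hand side tends to $C'$ uniformly on $\mathcal K$, by
Lemma \ref{l:proper} and Dini's theorem. So $\la v^K[q+1]\ra_{S'}$ is bounded
in $K$ for $S'\in\Sc$, which gives (S3). By Proposition \ref{p:core},
$\Sc=\{T^p\}$.
\end{proof}

\begin{proof}[Proof of {\rm(2)}$\Rightarrow${\rm(3)}]
We work along a subsequence for which $L^nS\to T^p$. The restriction of $S$ to
$\Ec$ is closed by the Skoda--El Mir theorem. Its images by $L^n$ have constant
mass and are supported on $\Ec$. Since $T^p$ has no mass on $\Ec$, this
restriction is zero.

Suppose that $S$ does not meet properly a fully attracting $E$. Let
$j\le\min(c,q+1)$ be minimal such that $\la v^K[j]\ra_S\ne o(K)$. Replacing $S$
by $S\wedge T^{q+1-j}$, which still satisfies (2), we can assume that
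$j=q+1\le c$. Then the function $m_q$ in \eqref{e:concave} is bounded below by
some $\eta>0$. Fix a large constant $K$, and set $R:=T_{v^K}^{q+1}$,
$\Gamma_n:=\Lambda^nR$ and $H:=d^nK$.

We first show that $S\otimes\Gamma_n$ avoids $\Delta$ at the scale $H$. By weak
continuity, there are smooth $S_n\in\Cc_p$ such that replacing $S$ by $S_n$
changes $\la v^K[q+1]\ra_{L^nS}$ and $\la\psi^H[k]\ra_{S\otimes\Gamma_n}$ by at
most $1/n$. As $L^nS$ and $L^n\omega^p$ have the same limit, \eqref{e:super}
gives $\Uc(S_n,\Gamma_n)=o(d^n)$. We conclude by Lemmas \ref{l:super} and
\ref{l:criterion}.

Next we bound $\Pi^H_{\Gamma_n}$ from below on $E$. Let $l:=\dim E$ and let $y$
be a general point of $E$. The set $f^{-n}(y)$ consists of $d^{ln}$ smooth
points of $E$, at which $f^n|_E$ is a local isomorphism. These points are the
poles of $\zeta:=\max(u_{n,y},v)$. Take $l$ holomorphic functions near $y$
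which restrict to coordinates of $E$ centred at $y$. Near a pole $x$, let
$x'\in\C^l$ be their compositions with $f^n$. Complete $x'$ to coordinates
$(x',x'')$ in which $E=\{x''=0\}$. By \eqref{e:schwarz}, there is $t_1>0$
independent of $n$ such that
\[
\zeta\le\max\big(d^{-n}\log|x'|,\ t_1\log|x''|\big)+O(1)\quad\text{near }x .
\]
Demailly's comparison theorem \cite[Chapter III, Section 7]{Dem} shows that
$T_\zeta^k$ has an atom of mass at least $d^{-ln}t_1^c$ at $x$. So
$\la\zeta^K[k+1]\ra_{[X]}\ge t_1^cK$ by \eqref{e:concave}. By (E1), (E2),
\eqref{e:bounded} and \eqref{e:skoda},
\[
d^{-n}\Pi^H_{\Gamma_n}(y)
=\la v^K[q+1],u_{n,y}^K[p]\ra_{[X]}-\la v^K[q+1]\ra_{[X]}\ge t_1^cK-C\ge1,
\]
provided that $K$ was chosen large enough. Moving $y$ by at most $2e^{-H}$
changes $\psi^H(y,\cdot)$ by $O(1)$. Hence $\Pi^H_{\Gamma_n}\ge d^n-O(1)$ on
the $e^{-H}$-neighbourhood of $E$.

This neighbourhood contains $\{v\le-BH\}$ for some constant $B$. Let $\kappa_n$
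be the restriction of $T_{v^{2BH}}^q\wedge S$ to the latter set. Its mass is
$m_q(BH)\ge\eta$. By \eqref{e:skoda}, we get
$\la\psi^H[p]\ra_{\kappa_n\otimes\Gamma_n}\ge\eta d^n-O(1)$. But
$\kappa_n\otimes\Gamma_n$ avoids $\Delta$, by Lemma \ref{l:functorial}(1). This
contradicts Lemma \ref{l:criterion} and completes the proof.
\end{proof}

\begin{thebibliography}{FLM83}

\bibitem[Ahn16]{Ahn16} T. Ahn, Equidistribution in higher codimension for
holomorphic endomorphisms of $\P^k$, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem[AV23]{AV23} T. Ahn and D.-V. Vu, Equidistribution for non-pluripolar
currents on compact K\"ahler manifolds, arXiv:2309.12099.

\bibitem[BGT15]{BGT15} J. Bell, D. Ghioca and T. Tucker, The dynamical
Mordell--Lang problem for Noetherian spaces, \emph{Funct. Approx. Comment.
Math.} 53 (2015).

\bibitem[BB23]{BB23} F. Bianchi and M. Br\'evard, Holomorphic motions of
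weighted periodic points, arXiv:2307.12734.

\bibitem[BD23]{BD23} F. Bianchi and T.-C. Dinh, Equilibrium states of
endomorphisms of $\P^k$ I: existence and properties, \emph{J. Math. Pures
Appl.} 172 (2023).

\bibitem[BrD01]{BrD01} J.-Y. Briend and J. Duval, Deux caract\'erisations de la
mesure d'\'equilibre d'un endomorphisme de $\P^k(\C)$, \emph{Publ. Math.
IH\'ES} 93 (2001).

\bibitem[Bro65]{Bro65} H. Brolin, Invariant sets under iteration of rational
functions, \emph{Ark. Mat.} 6 (1965).

\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, online book.

\bibitem[DS03]{DS03} T.-C. Dinh and N. Sibony, Dynamique des applications
d'allure polynomiale, \emph{J. Math. Pures Appl.} 82 (2003).

\bibitem[DS07]{DS07} T.-C. Dinh and N. Sibony, Pull-back of currents by
holomorphic maps, \emph{Manuscripta Math.} 123 (2007).

\bibitem[DS08]{DS08} T.-C. Dinh and N. Sibony, Equidistribution towards the
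Green current for holomorphic maps, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41
(2008).

\bibitem[DS09]{DS09} T.-C. Dinh and N. Sibony, Super-potentials of positive
closed currents, intersection theory and dynamics, \emph{Acta Math.} 203
(2009).

\bibitem[DS10]{DS10} T.-C. Dinh and N. Sibony, Equidistribution speed for
endomorphisms of projective spaces, \emph{Math. Ann.} 347 (2010).

\bibitem[DS18]{DS18} T.-C. Dinh and N. Sibony, Density of positive closed
currents, a theory of non-generic intersections, \emph{J. Algebraic Geom.} 27
(2018).

\bibitem[FJ03]{FJ03} C. Favre and M. Jonsson, Brolin's theorem for curves in
two complex dimensions, \emph{Ann. Inst. Fourier} 53 (2003).

\bibitem[FJ07]{FJ07} C. Favre and M. Jonsson, Eigenvaluations, \emph{Ann. Sci.
\'Ec. Norm. Sup\'er.} 40 (2007).

\bibitem[FS95]{FS95} J. E. Forn\ae ss and N. Sibony, Complex dynamics in higher
dimension II, in \emph{Modern methods in complex analysis}, Ann. of Math. Stud.
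137 (1995).

\bibitem[FLM83]{FLM83} A. Freire, A. Lopes and R. Ma\~n\'e, An invariant
measure for rational maps, \emph{Bol. Soc. Brasil. Mat.} 14 (1983).

\bibitem[Gig14]{Gig14} W. Gignac, Measures and dynamics on Noetherian spaces,
\emph{J. Geom. Anal.} 24 (2014).

\bibitem[Gue03]{Gue03} V. Guedj, Equidistribution towards the Green current,
\emph{Bull. Soc. Math. France} 131 (2003).

\bibitem[Kol98]{Kol98} S. Ko\l odziej, The complex Monge--Amp\`ere equation,
\emph{Acta Math.} 180 (1998).

\bibitem[Laz04]{Laz04} R. Lazarsfeld, \emph{Positivity in algebraic geometry
I}, Springer, 2004.

\bibitem[LM26]{LM26} Y. Luo and S. Meng, Totally invariant subvarieties of
$\mathbf P^n$, arXiv:2610.10103.

\bibitem[Lyu83]{Lyu83} M. Lyubich, Entropy properties of rational endomorphisms
of the Riemann sphere, \emph{Ergodic Theory Dynam. Systems} 3 (1983).

\bibitem[RS97]{RS97} A. Russakovskii and B. Shiffman, Value distribution for
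sequences of rational mappings and complex dynamics, \emph{Indiana Univ. Math.
J.} 46 (1997).

\bibitem[Taf11]{Taf11} J. Taflin, Equidistribution speed towards the Green
current for endomorphisms of $\P^k$, \emph{Adv. Math.} 227 (2011).

\end{thebibliography}

\end{document}
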